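# Kellerer's theorem in every dimension, via Markov selection with prescribed marginals

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every family of probability measures on $\mathbb R^d$, or on a separable Banach space, that increases in convex order is the family of marginals of a martingale that is Markov in its natural filtration. Kellerer proved this for $d=1$ in 1972. We deduce it from a selection theorem: a compact, stochastically equicontinuous set of laws with common marginals that is stable under concatenation contains a Markov law. We also obtain Markov versions of Lisini's theorem, of the superposition principle for Fokker–Planck equations, and of the Kamae–Krengel theorem.

## 1. Introduction

For a process $X$ put $\mathcal F_t=\sigma(X_s:s\le t)$. As in [Ke, BJ1], we call $X$ *Markov* if
$$\mathbb E[f(X_u)\mid\mathcal F_t]=\mathbb E[f(X_u)\mid X_t]\qquad\text{for all }t\le u\text{ and all bounded Borel }f.\tag{1}$$

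For probability measures with finite first moment on a separable Banach space, write $\mu\le_c\nu$ if $\int\varphi\,d\mu\le\int\varphi\,d\nu$ for all convex Lipschitz $\varphi$. On $\mathbb R^d$ this is the usual convex order. A family $(\mu_t)$ that increases in this order is a *peacock*. By Jensen's inequality, the marginals of a martingale form a peacock.

### Previous results

Strassen [St] proved that every peacock on $\mathbb R^d$ indexed by $\mathbb N$ comes from a Markov martingale. Kellerer [Ke] proved this in continuous time for $d=1$; see also [Lo, BHS]. For $d\ge2$ a martingale with the given marginals exists (Doob [Do] in the compact case, Hirsch–Roynette [HR] in general). Whether it can be chosen Markov is posed as an open problem in [BJ1, BPS, BHJ].

The difficulty is that (1) is not preserved by weak limits. In dimension one this is overcome with Lipschitz kernels, but Juillet [Ju] showed that such kernels need not exist in $\mathbb R^2$.

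The best positive result for $d\ge2$ is due to Pammer, Robinson and Schachermayer [PRS]. For a weakly continuous square-integrable peacock and $\varepsilon,\delta>0$, they construct a strong Markov martingale with the *regularized* marginals $\mu_t*N(0,\varepsilon(t+\delta)\mathrm{Id})$. They also give counterexamples in $\mathbb R^4$. In that paper the filtration is enlarged to satisfy the usual conditions, so $\mathcal F_t$ is replaced by $\mathcal F_{t+}$. The resulting Markov property is stronger than (1).

### New results

**Theorem A.** *Let $T$ be a totally ordered set, $B$ a separable real Banach space, and $(\mu_t)_{t\in T}$ a peacock on $B$. Then there is a Markov martingale $(X_t)_{t\in T}$ with $X_t\sim\mu_t$ for every $t\in T$.*

No regularization, continuity in time, or moment beyond the first is required. The next result shows that the obstruction in the enlarged filtration can always be confined to countably many times, and that it already occurs in the plane.

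**Theorem B.**

1. *For a weakly right-continuous peacock $(\mu_t)_{t\ge0}$ on $\mathbb R^d$, the martingale in Theorem A can be chosen càdlàg. It then satisfies (1) also for the usual augmentation of $(\mathcal F_t)$, at all but countably many $t$.*
2. *There is a weakly continuous, compactly supported peacock $(\mu_t)_{t\in[0,1]}$ on $\mathbb R^2$ such that every martingale with these marginals violates (1) at $t=0$ for the usual augmentation.*

Theorem A follows from a general selection principle. Let $I\subset\mathbb R$ be an interval, $E$ a Polish space with a bounded compatible metric $\rho$, and $(\mu_t)_{t\in I}$ probability measures on $E$. Let $\Pi$ be the set of laws on the product $\sigma$-field of $E^I$ with marginals $\mu_t$. Give $\Pi$ the topology of weak convergence of finite-dimensional distributions, and let $X$ be the canonical process.

For $P,Q\in\Pi$ and $r\in I$, the *concatenation* $P\otimes_rQ\in\Pi$ is the law under which $(X_t)_{t\le r}$ is distributed as under $P$, $(X_t)_{t\ge r}$ is distributed as under $Q$, and the two are conditionally independent given $X_r$. It exists by disintegration and Kolmogorov's extension theorem. A subset of $\Pi$ is *stable* if it is closed under every operation $\otimes_r$.

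**Theorem C.** *Let $\mathcal K\subset\Pi$ be nonempty, closed and stable, and suppose that*
$$\lim_{s\to t}\ \sup_{P\in\mathcal K}\mathbb E_P\,\rho(X_s,X_t)=0\qquad\text{for every }t\in I.\tag{2}$$
*Then $\mathcal K$ contains a Markov law.*

Section 5 gives three further applications. Two of them answer questions of Boubel and Juillet.

### Method

We start from the semiflow selection scheme of Basarić [Ba], which descends from Krylov [Kr] through work of Cardona–Kapitanski and Breit–Feireisl–Hofmanová. There, a compact family of solutions is shrunk to a single one while stability under continuation is preserved. Losses in weak limits are recorded by a monotone left-continuous energy, which exceeds the energy of the current state by a defect.

We use the same structure, with energy $\|\mathbb E[f(X_u)\mid\mathcal F_t]\|_2^2$. The current state carries the part $\|\mathbb E[f(X_u)\mid X_t]\|_2^2$, and the Markov property says that the defect vanishes.

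Krylov's Laplace functionals depend only on the marginals, so they are constant on $\Pi$ and select nothing. Instead we take a minimal stable set, as in the Ellis–Numakura lemma. We show that laws with small defect are dense in it, and conclude with Baire's theorem. A similar combination of minimality and category occurs in the Namioka–Asplund proof of the Ryll-Nardzewski theorem. Restarting when the defect becomes large is familiar from work of Feireisl and coauthors on dissipative solutions of the Euler equations.

## 2. Proof of the selection theorem

We may assume that $I$ is not a single point.

### 2.1 Concatenation

By the theorems of Prokhorov and Kolmogorov, $\Pi$ is a projective limit of compact sets of couplings. Hence it is compact Hausdorff.

A *product function* is a finite product $F=\prod_i f_i(X_{t_i})$ with $f_i$ bounded and Borel. The map $P\mapsto\mathbb E_PF$ is continuous on $\Pi$. Indeed, approximate each $f_i$ in $L^1(\mu_{t_i})$ by continuous functions with the same bound. Since the marginals are fixed, the error in $\mathbb E_PF$ tends to zero uniformly in $P$. These maps separate points of the compact space $\Pi$, so they generate its topology.

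Let $R=P\otimes_rQ$. Let $F$ and $G$ be bounded measurable functions of $(X_t)_{t\le r}$ and $(X_t)_{t\ge r}$, respectively. Take bounded versions $h(x)=\mathbb E_P[F\mid X_r=x]$ and $g(x)=\mathbb E_Q[G\mid X_r=x]$. By definition,
$$\mathbb E_R[FG]=\mathbb E_P[F\,g(X_r)]=\mathbb E_Q[h(X_r)\,G].\tag{3}$$
Applying (3) to product functions shows that **$\otimes_r$ is continuous in each variable separately**.

With $\mathcal F_{[r,t]}=\sigma(X_s:r\le s\le t)$, we also have
$$\mathbb E_R[G\mid\mathcal F_r]=g(X_r),\qquad \mathbb E_R[G\mid\mathcal F_t]=\mathbb E_Q[G\mid\mathcal F_{[r,t]}]\quad(t\ge r).\tag{4}$$
The first identity is immediate from (3). For the second, put $Z=\mathbb E_Q[G\mid\mathcal F_{[r,t]}]$. For bounded $\mathcal F_{[r,t]}$-measurable $H$,
$$\mathbb E_R[FHG]=\mathbb E_Q[h(X_r)HG]=\mathbb E_Q[h(X_r)HZ]=\mathbb E_R[FHZ],$$
and a monotone class argument finishes the proof.

### 2.2 Energy and defect

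A *test* is a pair $\tau=(u,f)$, where $u\in I$ and $f:E\to\mathbb R^k$ is bounded and Borel, for some $k$. Put $\|\tau\|^2=\int|f|^2d\mu_u$. For $t\in I_u:=I\cap(-\infty,u]$ define
$$e_t(P)=\mathbb E_P\big|\mathbb E_P[f(X_u)\mid\mathcal F_t]\big|^2,\qquad v_t(P)=\mathbb E_P\big|\mathbb E_P[f(X_u)\mid X_t]\big|^2 .$$
Then $0\le v_t\le e_t\le\|\tau\|^2=v_u$. The *defect* at time $t$ is
$$e_t(P)-v_t(P)=\mathbb E_P\big|\mathbb E_P[f(X_u)\mid\mathcal F_t]-\mathbb E_P[f(X_u)\mid X_t]\big|^2.\tag{5}$$
Write $\Delta_\tau(P)=\sup_{t\in I_u}\big(e_t(P)-v_t(P)\big)$.

**Lemma 1.** *Fix a test.*

1. *For $P\in\mathcal K$, the function $t\mapsto e_t(P)$ is nondecreasing and left-continuous.*
2. *For each $t$, the function $P\mapsto e_t(P)$ is lower semicontinuous.*
3. *The function $(t,P)\mapsto v_t(P)$ is lower semicontinuous on $I_u\times\mathcal K$.*

*Proof.* 1. Monotonicity is Jensen's inequality. If $t>\inf I$, then $X_s\to X_t$ in probability as $s\uparrow t$, by (2). So $\mathcal F_t$ and $\bigvee_{s<t}\mathcal F_s$ agree up to null sets. Martingale convergence gives left continuity.

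2. We have $e_t(P)=\sup_Z\mathbb E_P[2Z\cdot f(X_u)-|Z|^2]$, where the components of $Z$ range over linear combinations of product functions involving only times $\le t$. Each of these expectations is continuous in $P$.

3. Bounded Lipschitz functions are dense in $L^2(\mu_t)$. Hence $v_t(P)=\sup_hJ_h(t,P)$, where $h:E\to\mathbb R^k$ is bounded Lipschitz and
$$J_h(t,P)=\mathbb E_P\big[2h(X_t)\cdot f(X_u)-|h(X_t)|^2\big].$$
This is continuous in $P$, and $|J_h(s,P)-J_h(t,P)|\le C_{h,f}\,\mathbb E_P\rho(X_s,X_t)$. By (2), $J_h$ is jointly continuous. ∎

For a test $\tau=(u,f)$, a law $Q$ and a time $r<u$, define a new test
$$\tau^{Q,r}=(r,g),\qquad g(x)=\mathbb E_Q[f(X_u)\mid X_r=x],$$
using a bounded version of $g$. Note that $\|\tau^{Q,r}\|^2=v_r(Q)$.

**Lemma 2.** *Let $R=P\otimes_rQ$ and $\tau=(u,f)$. If $u\le r$, then $\Delta_\tau(R)=\Delta_\tau(P)$. If $u>r$, then*
$$\Delta_\tau(R)\le\max\Big\{\Delta_{\tau^{Q,r}}(P),\ \sup_{r<t\le u}\big(e_t(Q)-v_t(Q)\big)\Big\}.$$

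*Proof.* The first claim holds because $R=P$ on $\mathcal F_r$. Let $u>r$. By the first identity in (4) and the tower property, the defect of $R$ for $\tau$ at a time $t\le r$ equals the defect of $P$ for $\tau^{Q,r}$ at $t$.

For $r<t\le u$, the pair $(X_t,X_u)$ has the same law under $R$ and $Q$, so $v_t(R)=v_t(Q)$. The second identity in (4) and Jensen's inequality give $e_t(R)\le e_t(Q)$. ∎

### 2.3 A minimal stable set

By compactness, the intersection of a chain of nonempty closed stable sets is nonempty, closed and stable. Zorn's lemma therefore gives a minimal nonempty closed stable set $\mathcal M\subset\mathcal K$. For a finite set $\mathcal A$ of tests and $\varepsilon>0$, put
$$S(\mathcal A,\varepsilon)=\{P\in\mathcal M:\Delta_\tau(P)\le\varepsilon\text{ for all }\tau\in\mathcal A\}.$$

**Lemma 3.** *Each $S(\mathcal A,\varepsilon)$ is nonempty.*

*Proof. One test.* We show by induction on $j\ge1$ that $S(\{\tau\},\varepsilon)\ne\emptyset$ for every test $\tau=(u,f)$ with $\|\tau\|^2\le j\varepsilon$. For $j=1$, any law in $\mathcal M$ works.

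For $j>1$, take any $Q\in\mathcal M$ and set
$$H=\{t\in I_u:v_t(Q)\le\|\tau\|^2-\varepsilon\}.$$
Outside $H$ the defect of $Q$ is less than $\varepsilon$. If $H$ is empty, we are done.

Otherwise, $H$ is closed in $I_u$ by Lemma 1(3), and $u\notin H$. So $H$ has a largest element $r<u$. Since $\|\tau^{Q,r}\|^2=v_r(Q)\le(j-1)\varepsilon$, the induction hypothesis gives $P\in S(\{\tau^{Q,r}\},\varepsilon)$. By stability and Lemma 2, $P\otimes_rQ\in S(\{\tau\},\varepsilon)$.

*Several tests.* Use induction on the number of distinct times in $\mathcal A$. Tests with the same time can be merged into one vector-valued test, whose defect at each $t$ is the sum of theirs. This settles the case of a single time.

Otherwise, after merging, let $\tau$ be the test with the latest time and let $r$ be the second latest time. Choose $Q\in S(\{\tau\},\varepsilon)$. The set $\mathcal A'=(\mathcal A\setminus\{\tau\})\cup\{\tau^{Q,r}\}$ involves fewer times, so there is $P\in S(\mathcal A',\varepsilon)$. By Lemma 2, $P\otimes_rQ\in S(\mathcal A,\varepsilon)$. ∎

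The restarts in Lemma 3 may change the law a great deal. Minimality nevertheless gives density.

**Lemma 4.** *Each $S(\mathcal A,\varepsilon)$ is dense in $\mathcal M$.*

*Proof.* Let $\mathcal N=\bigcap_{\mathcal A,\varepsilon}\overline{S(\mathcal A,\varepsilon)}\subset\mathcal M$. The sets being intersected are compact, nonempty and directed downwards. So $\mathcal N$ is nonempty and closed. By minimality, it suffices to prove that $\mathcal N$ is stable.

Let $P,Q\in\mathcal N$ and $r\in I$. Fix $\mathcal A$, $\varepsilon$ and an open neighbourhood $U$ of $P\otimes_rQ$. Since $Q\in\overline{S(\mathcal A,\varepsilon)}$, continuity in the second variable gives
$$Q'\in S(\mathcal A,\varepsilon)\quad\text{with}\quad P\otimes_rQ'\in U.$$
With $Q'$ now fixed, form $\mathcal A'$ from $\mathcal A$ by replacing each test $\tau$ whose time exceeds $r$ by $\tau^{Q',r}$. Since $P\in\overline{S(\mathcal A',\varepsilon)}$, continuity in the first variable gives
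$$P'\in S(\mathcal A',\varepsilon)\quad\text{with}\quad P'\otimes_rQ'\in U.$$
By Lemma 2, $P'\otimes_rQ'\in S(\mathcal A,\varepsilon)$. As $U$, $\mathcal A$ and $\varepsilon$ were arbitrary, $P\otimes_rQ\in\mathcal N$. ∎

### 2.4 Proof of Theorem C

Let $D\subset I$ be a countable dense set containing those endpoints of $I$ that belong to $I$. Let $\mathcal L$ be a countable family of bounded Lipschitz functions that determines probability measures on $E$. For $a\le u$ in $D$ and $f\in\mathcal L$, use the test $\tau=(u,f)$ to define
$$m_{a,\tau}(P)=\min_{a\le t\le u}v_t(P),\qquad P\in\mathcal M.$$
By Lemma 1(3) and compactness of $[a,u]$, this function is lower semicontinuous. Its discontinuities therefore lie in the boundaries of the closed sets $\{m_{a,\tau}\le q\}$, $q\in\mathbb Q$. These boundaries are nowhere dense in $\mathcal M$. Since $\mathcal M$ is compact Hausdorff, Baire's theorem gives $P\in\mathcal M$ at which all the countably many functions $m_{a,\tau}$ are continuous. We show that $P$ is Markov.

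Fix such $a$ and $\tau$, and let $\varepsilon>0$. By the choice of $P$ and Lemma 1(2), the inequalities
$$m_{a,\tau}(Q)<m_{a,\tau}(P)+\varepsilon,\qquad e_a(Q)>e_a(P)-\varepsilon$$
hold for all $Q$ in a neighbourhood of $P$ in $\mathcal M$. By Lemma 4, one such $Q$ has $\Delta_\tau(Q)\le\varepsilon$. For this $Q$ and every $t\in[a,u]$,
$$v_t(Q)\ge e_t(Q)-\varepsilon\ge e_a(Q)-\varepsilon>e_a(P)-2\varepsilon.$$
Hence $m_{a,\tau}(P)\ge e_a(P)-3\varepsilon$. Letting $\varepsilon\to0$, we obtain
$$v_t(P)\ge e_a(P)\qquad\text{for every }t\in I_u\text{ and every }a\in D\text{ with }a\le t.$$
If $t\in D$, take $a=t$. Otherwise let $a\uparrow t$ and use Lemma 1(1). In both cases $v_t(P)=e_t(P)$.

By (5), identity (1) holds for $f\in\mathcal L$, $u\in D$ and **every** $t\in I_u$. For arbitrary $u>t$, choose $u_n\in D$ with $u_n>t$ and $u_n\to u$. By (2), $f(X_{u_n})\to f(X_u)$ in $L^1(P)$, so (1) holds for this $u$ too. Since $\mathcal L$ is countable and determines measures, the regular conditional laws of $X_u$ given $\mathcal F_t$ and given $X_t$ agree almost surely. ∎

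### 2.5 A version for couplings

The *composition* of a coupling of $(\mu_s,\mu_r)$ and a coupling of $(\mu_r,\mu_t)$ is the joint law of the endpoints of the corresponding two-step Markov chain.

**Corollary 5.** *For $s<t$ in $I$, let $\mathcal C_{s,t}$ be a nonempty weakly closed set of couplings of $\mu_s$ and $\mu_t$. Suppose that compositions of elements of $\mathcal C_{s,r}$ and $\mathcal C_{r,t}$ lie in $\mathcal C_{s,t}$, and that*
$$\lim_{s\to t}\ \sup\Big\{\int\rho\,d\pi:\pi\in\mathcal C_{s\wedge t,\,s\vee t}\Big\}=0\qquad\text{for every }t\in I.\tag{6}$$
*Then there is a stochastically continuous Markov process with $\operatorname{Law}(X_s,X_t)\in\mathcal C_{s,t}$ for all $s<t$.*

*Proof.* Let $\mathcal K$ be the set of $P\in\Pi$ that satisfy all these two-time constraints. Each constraint is closed. Any finitely many of them are met by a Markov chain on the times involved, with independent coordinates at all other times. So $\mathcal K$ is closed, and nonempty by compactness.

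For $s<r<t$, the law of $(X_s,X_t)$ under $P\otimes_rQ$ is the composition of $\operatorname{Law}_P(X_s,X_r)$ and $\operatorname{Law}_Q(X_r,X_t)$. So $\mathcal K$ is stable. Finally, (6) gives (2), and Theorem C applies. ∎

## 3. Proof of Theorem A

Choose functionals $\ell_1,\ell_2,\dots$ in the unit ball of $B^*$ that separate points. Put
$$\psi(x)=\sum_n2^{-n}\sqrt{1+\ell_n(x)^2},\qquad\Psi(\mu)=\int\psi\,d\mu,\qquad\rho(x,y)=\|x-y\|\wedge1.$$
The function $\psi$ is convex and Lipschitz. A coupling $\pi=\operatorname{Law}(X,Y)$ with integrable marginals is a *martingale coupling* if $\mathbb E[Y\mid X]=X$. Equivalently,
$$\int h(x)\,\ell_n(y-x)\,d\pi=0\qquad\text{for all }h\in C_b(B)\text{ and all }n.\tag{7}$$

We use Strassen's theorem [St]: two measures on $\mathbb R^n$ in convex order have a martingale coupling. The following facts are standard, and we include proofs.

**Lemma 6.**

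1. *If $\mu\le_c\nu$ on $B$, then $\mu$ and $\nu$ have a martingale coupling.*
2. *A martingale coupling whose marginals have the same value of $\Psi$ is concentrated on the diagonal.*
3. *The set $\{\mu:\mu\le_c\nu\}$ is tight, and $\|x\|$ is uniformly integrable over it.*

*Proof.* 1. Let $L=(\ell_1,\dots,\ell_n)$, and let $(U,V)$ be a martingale coupling of $L_\#\mu\le_cL_\#\nu$. Given $(U,V)$, draw $X$ and $Y$ independently from $\mu(\cdot\mid L=U)$ and $\nu(\cdot\mid L=V)$. Then $\mathbb E[LY\mid X]=\mathbb E[V\mid U]=LX$. So the couplings of $\mu$ and $\nu$ that satisfy (7) for $\ell_1,\dots,\ell_n$ form a nonempty compact set. Intersect these decreasing sets over $n$.

2. Equality must hold in the conditional Jensen inequality for each term of $\psi$. Strict convexity of $z\mapsto\sqrt{1+z^2}$ gives $\ell_n(X)=\ell_n(Y)$ a.s. for every $n$.

3. Testing with $(\|x\|-R)^+$ gives uniform integrability. For tightness, choose convex hulls $K_j$ of finite sets with $\int\operatorname{dist}(x,K_j)\,d\nu\le4^{-j}$. The integrand is convex and Lipschitz, so the same bound holds for every $\mu\le_c\nu$. The set $\bigcap_{j>n}\{\operatorname{dist}(\cdot,K_j)\le2^{-j}\}$ is closed and totally bounded, hence compact. Its $\mu$-measure is at least $1-2^{-n}$. ∎

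By part 3, integrals of Lipschitz functions converge along weakly convergent sequences dominated by a fixed $\nu$. Likewise, (7) passes to weak limits of couplings whose marginals are dominated by $\nu$.

**Step 1: filling in the peacock.** We use a standard reparametrization. Let $\Sigma=\{\Psi(\mu_t):t\in T\}$, and let the interval $I$ be its convex hull. By Lemma 6(1) and (2), comparable measures with the same value of $\Psi$ coincide. So $\nu_{\Psi(\mu_t)}:=\mu_t$ defines a peacock indexed by $\Sigma$.

Let $\Sigma'$ be the closure of $\Sigma$ in $I$. For $a\in\Sigma'\setminus\Sigma$, choose $a_n\in\Sigma$ with $a_n\to a$. Some $b\in\Sigma$ exceeds $a$. By Lemma 6(3), a subsequence of $\nu_{a_n}$ converges weakly, and we call its limit $\nu_a$. Then $\Psi(\nu_a)=a$. The order passes to these limits, so $(\nu_a)_{a\in\Sigma'}$ is a peacock.

Each component of $I\setminus\Sigma'$ is an interval $(a,b)$ with $a,b\in\Sigma'$. On it set
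$$\nu_{(1-\theta)a+\theta b}=(1-\theta)\nu_a+\theta\nu_b,\qquad 0<\theta<1.$$
We obtain a peacock $(\nu_a)_{a\in I}$ with $\Psi(\nu_a)=a$ for all $a\in I$.

**Step 2: selection.** Let $\mathcal C_{a,b}$ be the set of martingale couplings of $\nu_a$ and $\nu_b$. These sets are nonempty by Lemma 6(1), closed by (7), and stable under composition by the tower property.

Suppose that (6) fails at $a\in I$. Then there are $\eta>0$, $a_n\to a$ and $\pi_n\in\mathcal C_{a_n\wedge a,\,a_n\vee a}$ with $\int\rho\,d\pi_n\ge\eta$. All marginals of the $\pi_n$ are dominated by $\nu_b$, where $b=\max\{a,a_1,a_2,\dots\}\in I$. By Lemma 6(3), a subsequence converges to a martingale coupling $\pi$ whose two marginals both have $\Psi$-value $a$. Lemma 6(2) gives $\int\rho\,d\pi=0$, a contradiction.

Corollary 5 now yields a stochastically continuous Markov process $(Y_a)_{a\in I}$ whose two-time laws are martingale couplings. For $a<b$,
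$$\mathbb E[Y_b\mid Y_c,\ c\le a]=\mathbb E[Y_b\mid Y_a]=Y_a.$$
Since $t\mapsto\Psi(\mu_t)$ is nondecreasing, $X_t:=Y_{\Psi(\mu_t)}$ is a Markov martingale with marginals $\mu_t$. ∎

## 4. Proof of Theorem B

**Part 1.** By Lemma 6(3), $t\mapsto\Psi(\mu_t)$ is right-continuous. So the martingale $X$ constructed above is right-continuous in probability. Doob's regularization theorem gives a càdlàg modification, which still satisfies (1).

The $\sigma$-field generated by this modification is countably generated, so its $L^2$ space is separable. The subspaces $L^2(\mathcal F_{t+})\ominus L^2(\mathcal F_t)$, $t\ge0$, are mutually orthogonal. Hence only countably many are nonzero. At every other time, $\mathcal F_{t+}=\mathcal F_t$ up to null sets. ∎

**Part 2.** The example is a planar variant of the four-dimensional ones in [PRS]. Put
$$A=\bigcup_{n\ge0\text{ even}}[2^{-n-1},2^{-n}],\qquad\alpha(t)=\operatorname{Leb}(A\cap[0,t]),\qquad\beta(t)=t-\alpha(t).$$
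Both functions are continuous and nondecreasing, and positive for $t>0$. Let $\xi,\epsilon_1,\epsilon_2$ be independent, with $\xi$ uniform on $\{1,2\}$ and $\epsilon_i$ uniform on $\{\pm1\}$. Define
$$\mu_t=\operatorname{Law}\big(\xi\alpha(t)\epsilon_1,\ \xi\beta(t)\epsilon_2\big).$$
For convex $\varphi$, the function $(x,y)\mapsto\mathbb E\varphi(\xi x\epsilon_1,\xi y\epsilon_2)$ is convex and even in each variable. It is therefore nondecreasing in each variable on $[0,\infty)$. So $(\mu_t)$ is a peacock.

Let $X$ be any martingale with these marginals. For $t>0$,
$$\xi_t:=|X^1_t|/\alpha(t)=|X^2_t|/\beta(t)\quad\text{a.s.}$$
On each interval $[2^{-n-1},2^{-n}]$, one of $\alpha,\beta$ is constant. The corresponding coordinate of $X$ has constant second moment there, so its increments there vanish a.s. It follows that $\xi_t=\xi_1$ a.s. for every $t>0$.

Thus $\xi_1$, a nonconstant function of $X_1$, is measurable for the augmented $\mathcal F_{0+}$. Since $X_0=0$, identity (1) fails at $t=0$ for that filtration. ∎

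## 5. Further applications

### 5.1 Curves in Wasserstein space

Lisini [Li] proved the next theorem without the Markov property. Boubel and Juillet obtained it for $E=\mathbb R$ and $p=2$, and asked about $\mathbb R^d$ and metric spaces [BJ1, BJ2].

**Theorem D.** *Let $(E,d)$ be complete and separable, and let $1<p<\infty$. Let $(\mu_t)_{t\in[0,1]}$ be an absolutely continuous curve in $(\mathcal P_p(E),W_p)$ with metric speed $w\in L^p(0,1)$. Then there is a Markov process with marginals $\mu_t$ and absolutely continuous paths such that*
$$\mathbb E\int_0^1|\dot X_t|^p\,dt=\int_0^1w^p\,dt.$$

*Proof.* Let $\mathcal C_{s,t}$ consist of the couplings $\pi$ with $\|d\|_{L^p(\pi)}\le\int_s^tw$. These sets contain the optimal couplings and are closed. They are stable under composition by Minkowski's inequality, and they satisfy (6) with $\rho=d\wedge1$. Let $X$ be given by Corollary 5.

Define $g_n=2^nd(X_{k2^{-n}},X_{(k+1)2^{-n}})$ on $[k2^{-n},(k+1)2^{-n})$. By the triangle inequality and convexity, $\int g_n^p$ increases with $n$. By Hölder's inequality, its expectation is at most $\int w^p$. So $\Lambda=\sup_n\int g_n^p$ satisfies $\mathbb E\Lambda\le\int w^p$.

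On $\{\Lambda<\infty\}$, any weak $L^p$ limit point $g$ of $(g_n)$ satisfies $\int g^p\le\Lambda$ and $d(X_s,X_t)\le\int_s^tg$ for dyadic $s<t$. Hence the path extends from the dyadic times to an absolutely continuous curve with $\int|\dot X|^p\le\Lambda$. By stochastic continuity, this extension is a modification of $X$. This proves "$\le$".

The reverse inequality follows from $W_p(\mu_s,\mu_t)^p\le(t-s)^{p-1}\int_s^t\mathbb E|\dot X_r|^p\,dr$ and Lebesgue differentiation. ∎

### 5.2 Fokker–Planck equations

Let $b:[0,1]\times\mathbb R^d\to\mathbb R^d$ and $a:[0,1]\times\mathbb R^d\to\mathbb R^{d\times d}$ be Borel, with $a$ symmetric and nonnegative definite. Put $L_t\varphi=b\cdot\nabla\varphi+\frac12a:\nabla^2\varphi$. Let $(\mu_t)$ be a weakly continuous curve of probability measures that solves $\partial_t\mu_t=L_t^*\mu_t$ in distributions and satisfies
$$\int_0^1\!\!\int(|a|+|b|)\,d\mu_t\,dt<\infty.$$
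Let $\mathcal S$ be the set of laws on $C([0,1];\mathbb R^d)$ with marginals $\mu_t$ under which
$$M_t^\varphi=\varphi(X_t)-\int_0^tL_s\varphi(X_s)\,ds$$
is a martingale for every $\varphi\in C_c^\infty(\mathbb R^d)$.

The Ambrosio–Figalli–Trevisan superposition principle [Tr, Theorem 2.5] says that $\mathcal S\ne\emptyset$. Markov elements of $\mathcal S$ were known under additional hypotheses. These include a restricted uniqueness assumption [BCR], assumptions on the generator or on relative entropy [ABG], and, for $a=0$, regularity assumptions [Pi1, Pi2]. For the property (1), no additional hypothesis is needed.

**Theorem E.** *$\mathcal S$ contains a Markov law.*

*Proof. Tightness.* Under $P\in\mathcal S$ we have $X=X_0+\int b\,ds+N$, where $N$ is a continuous local martingale with covariation $\int a\,ds$. Let $\chi_s$ be the indicator of $\{(|a|+|b|)(s,X_s)\le R\}$, and put
$$X^R=X_0+\int\chi b\,ds+\int\chi\,dN.$$
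Then $\mathbb E_P|X_t^R-X_s^R|^4\le C_R|t-s|^2$. So for fixed $R$ the laws of $X^R$, $P\in\mathcal S$, are tight. By Doob's inequality,
$$\mathbb E_P\sup_t|X_t-X_t^R|\le\eta_R+C_d\sqrt{\eta_R},\qquad\eta_R=\iint_{|a|+|b|>R}(|a|+|b|)\,d\mu_t\,dt.$$
The bound is independent of $P$ and tends to $0$ as $R\to\infty$. Hence $\mathcal S$ is tight.

*Closedness.* The laws with marginals $(\mu_t)$ form a closed set. Let $s<t$, and let $H$ be bounded, continuous and $\mathcal F_s$-measurable. Approximate $L\varphi$ in $L^1(\mu_t\,dt)$ by bounded continuous functions. This shows that, on that closed set, $P\mapsto\mathbb E_P[H(M_t^\varphi-M_s^\varphi)]$ is a uniform limit of continuous functions. So $\mathcal S$ is closed, and therefore compact.

*Stability.* For $P,Q\in\mathcal S$, the concatenation $P\otimes_rQ$ is again a law on continuous paths. The martingale property on $[0,r]$ is inherited from $P$. For $r\le s<t$, identity (4), extended to integrable $G$, gives
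$$\mathbb E_{P\otimes_rQ}[M_t^\varphi-M_s^\varphi\mid\mathcal F_s]=\mathbb E_Q[M_t^\varphi-M_s^\varphi\mid\mathcal F_{[r,s]}]=0.$$

Thus the image of $\mathcal S$ in $\Pi$ is nonempty, compact and stable. Tightness gives (2), and Theorem C applies. ∎

In particular, let $dZ_t=\beta_t\,dt+\sigma_t\,dW_t$ be an Itô process with $\mathbb E\int_0^1(|\beta_t|+|\sigma_t\sigma_t^\top|)\,dt<\infty$. By Itô's formula, its marginals solve the equation above with
$$b(t,x)=\mathbb E[\beta_t\mid Z_t=x],\qquad a(t,x)=\mathbb E[\sigma_t\sigma_t^\top\mid Z_t=x].$$
So the mimicking diffusion of Gyöngy [Gy] and Brunick–Shreve [BS] can always be chosen Markov.

### 5.3 Increasing processes

Kamae and Krengel [KK] constructed increasing processes with given marginals on ordered Polish spaces. Boubel and Juillet [BJ1] obtained Markov ones for $E=\mathbb R$ and asked about general $E$.

**Theorem F.** *Let $E$ be Polish with a closed partial order $\preceq$. Suppose that $t\mapsto\int f\,d\mu_t$ is nondecreasing on $\mathbb R$ for every bounded increasing Borel $f$. Then there is a Markov process with marginals $\mu_t$ such that $X_s\preceq X_t$ a.s. whenever $s<t$. If order intervals in $E$ are compact, all paths can be taken increasing.*

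*Proof.* We first embed $E$ in $C=\{0,1\}^{\mathbb N}$ with the coordinatewise order. Write $\{(x,y):x\not\preceq y\}=\bigcup_nU_n\times V_n$ with $U_n,V_n$ open. The upper set ${\uparrow}U_n$ and the lower set ${\downarrow}V_n$ that they generate are disjoint and analytic.

Fix $n$ and put $B_0=U_n$. By Lusin's separation theorem, choose inductively Borel sets $B_{k+1}\supset{\uparrow}B_k$ disjoint from ${\downarrow}V_n$. Their union $A_n$ is a Borel upper set that contains $U_n$ and misses $V_n$. The Borel map $j=(\mathbf 1_{A_n})_n$ then satisfies $x\preceq y\iff j(x)\le j(y)$. It is injective, so it is a Borel isomorphism onto a Borel subset of $C$.

On $C$ take $\rho(x,y)=\sum2^{-n}|x_n-y_n|$ and $\Psi(\lambda)=\int\sum2^{-n}x_n\,d\lambda$. By Strassen [St], two laws on $C$ are stochastically ordered exactly when they have a coupling supported on $\{x\le y\}$. In particular, the stochastic order is weakly closed. Every such coupling $\pi$ of $\lambda$ and $\lambda'$ satisfies
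$$\int\rho\,d\pi=\Psi(\lambda')-\Psi(\lambda).\tag{8}$$
So comparable laws with equal $\Psi$ coincide. Since $\mathcal P(C)$ is compact, Step 1 of Section 3 embeds $(j_\#\mu_t)$ in a stochastically increasing family $(\nu_a)_{a\in I}$ with $\Psi(\nu_a)=a$. By (8), Corollary 5 applies to the ordered couplings and gives a Markov process $Y$. Then $X_t=j^{-1}(Y_{\Psi(j_\#\mu_t)})$, which is defined a.s. for each $t$, proves the first assertion.

Now assume that order intervals are compact. Let $D$ be a countable dense set containing the discontinuities of $t\mapsto\Psi(j_\#\mu_t)$. Discard a null set so that $X$ is increasing on $D$. Put $X'_t=X_t$ for $t\in D$, and $X'_t=\lim_{D\ni q\uparrow t}X_q$ otherwise. The limit exists because the values eventually lie in a compact order interval and any two cluster points dominate each other.

All paths of $X'$ are increasing. For $t\notin D$ and $p<t<q$ with $p,q\in D$, both $jX_t$ and $jX'_t$ lie a.s. between $jX_p$ and $jX_q$. Hence
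$$\mathbb E\rho(jX_t,jX'_t)\le\Psi(j_\#\mu_q)-\Psi(j_\#\mu_p),$$
which tends to $0$ as $p,q\to t$. So $X'$ is a modification of $X$. ∎
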